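# Scalar conservation laws with fluxes of finite smoothness. Interior regularity and the Lions–Perthame–Tadmor conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study bounded entropy solutions of scalar conservation laws whose flux is non-degenerate with exponent $\alpha$. Lions, Perthame and Tadmor proved fractional differentiability of every order below $\alpha/(2+\alpha)$ and conjectured that the optimal order is $\alpha$. We show that for $C^2$ fluxes and $\alpha<1$ neither number is the right one. An iteration in Nikolskii spaces gives, in any dimension, every order below $\alpha/(1+\sqrt{(1-\alpha)(1+3\alpha)})$. In dimensions $d\ge2$ no order above $\alpha/(2+\alpha-2\alpha^2)$ is possible, and for $d=1$ the optimal order is exactly $\alpha/(2-\alpha)$. More generally, the conjecture fails in every dimension for fluxes of class $C^{1+r}$ with $1\le r<1/\alpha$. For $d=1$ this threshold is sharp.

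## 1. Introduction

We consider bounded entropy solutions of
$$u_t+\operatorname{div}_xF(u)=0\qquad\text{in }\Omega=(0,\infty)\times\mathbb R^d. \tag{1}$$
The model fluxes are $F(v)=|v|^{1+1/\alpha}$ for $d=1$ and $F(v)=(v^2,\dots,v^{d+1})$. Our precise hypothesis, which measures nonlinearity by an exponent $\alpha\in(0,1]$, is stated in Section 4.2.

We ask how many derivatives a solution gains at positive times. Velocity averaging answers this using only the finiteness of the entropy dissipation. We use in addition that a more regular solution dissipates less through its small oscillations, which in turn makes it more regular.

The scheme comes from Burczak and Kaplický [4], who built on [3] to treat the evolutionary symmetric $p$-Laplacian. A localized energy estimate for differences has a Nikolskii seminorm of the solution on its right-hand side. Combined with information read off from the equation, it returns a better seminorm on a smaller set. One starts from differentiability zero and iterates towards a fixed point. For (1), the iteration map sends zero to the classical averaging exponent, and its fixed point is strictly larger. Examples show that this fixed point is close to optimal.

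## 2. Motivation and known results

Entropy solutions were constructed by Kruzhkov [12]. Lions, Perthame and Tadmor [13] proved that, under Assumption 1 below, $u(t)\in W^{s,1}_{\rm loc}$ for $t>0$ and $s<\alpha/(2+\alpha)$. They conjectured the same conclusion for all $s<\alpha$. Oscillating solutions show that $\alpha$ cannot be exceeded: see De Lellis and Westdickenberg [6], Junca [11], and the recent work of Cheverry, Harb and Junca [5].

The improvements of [13] known to us need further hypotheses or $d=1$.

- Tadmor and Tao [16] reach $\alpha/(1+2\alpha)$ under an extra condition on $F''$. Gess and Lamy [7] discuss the restrictions this imposes, and obtain other exponents under finer assumptions on the degeneracies.
- Jabin [9] reaches $\alpha$ for solutions obeying an Oleinik-type bound.
- For $d=1$, the order $\alpha$ is known for convex fluxes [2] and for smooth fluxes with finitely many degeneracies of finite order [14]; see also [8]. For general one-dimensional fluxes, Marconi's estimate [14] corresponds to the order $\alpha/2$.

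A proof of the conjecture was announced in the preprint [17]. We do not use it, and Theorem 3 shows that the conjecture cannot follow from Assumption 1 alone.

## 3. Plan of the paper

Section 4 fixes the notation and hypotheses. The results are stated in Section 5 and proved in Section 6. Three lemmas that concern only the flux are collected in Section 7, the Appendix.

## 4. Preliminaries

### 4.1. Notation

We write $n=d+1$, $y=(t,x)$ and $\Delta_zg=g(\cdot+z)-g$. The operators $\nabla$ and $\operatorname{div}$ act in $y$. Constants $c,C>0$ may change from line to line. They may depend on the flux, on fixed exponents and sets, and on regularity bounds already established.

Fix an even $\phi\in C_c^\infty(B_1)$ with $\phi\ge0$, $\int\phi=1$ and $\phi>0$ on $\overline B_{1/2}$. Put $\phi_h=h^{-n}\phi(\cdot/h)$. For non-integer $r$, $C^{1+r}$ denotes the Hölder class.

### 4.2. Structure of nonlinearity

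Solutions are normalized to take values in $[0,1]$. Put $A(v)=(v,F(v))$ and $a=A'$.

**Assumption 1.** $F\in C^2([0,1];\mathbb R^d)$, and there are $\alpha\in(0,1]$ and $K>0$ such that
$$|\{v\in[0,1]:|a(v)\cdot\zeta|\le\lambda\}|\le K\lambda^\alpha\qquad\text{for all }\lambda>0,\ \zeta\in\mathbb R^n,\ |\zeta|=1 .$$

We extend $a$ by constants to a bounded Lipschitz function on $\mathbb R$.

### 4.3. Entropy solutions

Let $f(y,v)=\mathbf 1_{\{u(y)>v\}}$. A distributional solution $u:\Omega\to[0,1]$ of (1) is an *entropy solution* if
$$m(\cdot,v):=-\operatorname{div}\int_v^\infty a(w)f(\cdot,w)\,dw$$
is a nonnegative measure for every $v$. It vanishes for $v\notin(0,1)$. We take the representative of $u$ that is continuous in time with values in $L^1_{\rm loc}$. From [12] we use existence, uniqueness, convergence of vanishing viscosity, and local $L^1$-contraction with finite speed of propagation.

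Let $f_h$ and $m_h$ be the convolutions with $\phi_h$ in $y$. Let $\rho_h(y,\cdot)$ be the probability measure with $f_h(y,v)=\rho_h(y,(v,\infty))$. It is the distribution of the values of $u$ near $y$. The function $m_h\ge0$ is Lipschitz in $v$, and
$$a(v)\cdot\nabla f_h=\partial_vm_h,\qquad|\nabla f_h|\le C/h. \tag{2}$$

### 4.4. Nikolskii spaces

For $0\le s<1$ we write $u\in N^{s,1}_{\rm loc}$ if $\|\Delta_zu\|_{L^1(U)}\le C_U|z|^s$ for every relatively compact $U$ and all small $z$. For $0<s'<s$ one has $N^{s,1}_{\rm loc}\subset W^{s',1}_{\rm loc}\subset N^{s',1}_{\rm loc}$. Since $f$ is an indicator function,
$$|\Delta_zu|=\int|\Delta_zf|\,dv=\int|\Delta_zf|^2\,dv. \tag{3}$$

## 5. Results

We use the notation
$$\Phi(s)=\Big(\frac2\alpha-3+\frac4{1+s}\Big)^{-1},\qquad s_*=\frac{\alpha}{1+\sqrt{(1-\alpha)(1+3\alpha)}},\qquad p=\frac1\alpha\Big(1+\frac1r\Big).$$
The map $\Phi$ increases on $[0,1]$ and $\Phi(0)=\alpha/(2+\alpha)$. Its fixed points solve $(2-3\alpha)s^2+2s=\alpha$, and $s_*$ is the smallest positive one. Hence
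$$s<\Phi(s)<s_*\qquad\text{for }0\le s<s_*. \tag{4}$$

### 5.1. A short version of the main results

Let $\sigma_d(\alpha)$ be the supremum of those $s$ for which Assumption 1 implies $u(t)\in W^{s,1}_{\rm loc}(\mathbb R^d)$ for all entropy solutions and all $t>0$.

**Corollary 1.** Let $0<\alpha<1$. Then $\sigma_1(\alpha)=\dfrac\alpha{2-\alpha}$, and for $d\ge2$
$$\frac\alpha{2+\alpha}<s_*\le\sigma_d(\alpha)\le\frac\alpha{2+\alpha-2\alpha^2}<\sigma_1(\alpha)<\alpha .$$

For instance, at $\alpha=1/2$ the known exponent was $1/5$ and the conjectured one was $1/2$. In fact $\sigma_1=1/3$, and $0.236<\sigma_d\le0.25$ for $d\ge2$.

**Corollary 2.** For fluxes of class $C^{1+r}$, the Lions–Perthame–Tadmor conjecture is false in every dimension if $1\le r<1/\alpha$. For $d=1$ it is true if $r\ge1/\alpha$.

### 5.2. Full main results

Both corollaries follow at once from the next three theorems.

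**Theorem 1.** Let $d\ge1$ and let Assumption 1 hold. For every $s<s_*$, every entropy solution belongs to $N^{s,1}_{\rm loc}(\Omega)$, and $u(t)\in N^{s,1}_{\rm loc}(\mathbb R^d)$ for every $t>0$.

**Theorem 2.** Let $d=1$, let Assumption 1 hold, and let $F\in C^{1+r}$ with $1\le r\le1/\alpha$. Then every entropy solution satisfies $u(t)\in N^{s,1}_{\rm loc}(\mathbb R)$ for all $t>0$ and $s<1/(p-1)$.

**Theorem 3.** Let $0<\alpha<1$, $1\le r<1/\alpha$ and $s<1$. Suppose that
$$s>\frac1{p-1}\ \text{ if }d=1,\qquad s>\frac1{p+1-2r\alpha}\ \text{ if }d\ge2 .$$
Then there are $F\in C^{1+r}$ satisfying Assumption 1 with exponent $\alpha$, and an entropy solution, such that $u(t)\notin N^{s,1}_{\rm loc}(\mathbb R^d)$ for every $t\in[0,1]$.

**Remark 1.** We do not determine $\sigma_d(\alpha)$ exactly for $d\ge2$. The upper bound equals $\Phi(\sigma_1(\alpha))$. As $\alpha\to0$ the two bounds differ by $O(\alpha^4)$, whereas the gain over [13] is of order $\alpha^3$. For small $\alpha$ the counterexamples have any prescribed finite smoothness. For $C^\infty$ fluxes with $d\ge2$ we claim nothing beyond Theorem 1.

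### 5.3. Comparison with the available techniques

*Velocity averaging.* For $d\ge2$ and $\alpha<1/2$, Corollary 1 gives $\sigma_d(\alpha)<\alpha/(1+2\alpha)$. So the additional hypothesis of [16] cannot be dropped. Our transport argument works in physical space, in the spirit of Jabin and Vega [10]. The identity behind Lemma 1 is Perthame's [15]. The new points are Lemma 2 and its use in the iteration.

*One dimension.* Theorem 2 does not need the iteration, because oscillations on a line can be counted. Step 2 of Lemma 3 is a form of Marconi's length estimate [14]. We gain one power of the height by applying it only while the height changes by a bounded factor.

## 6. Proofs

### 6.1. The difficulty

This subsection is a heuristic guide and is not used in the proofs.

An oscillation of height $\ell$ and wavelength $h$ forces dissipation of order at least $\ell^{1+2/\alpha}/h$. Comparing this with the total dissipation gives $\alpha/(2+\alpha)$. Lemma 1 offers a much smaller bound, but it sees $m$ only at values that $u$ takes nearby. A shock, however, dissipates precisely at the values that it skips.

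Lemma 2 extends the bound to values within distance $\ell$ of those taken. If $u$ has $s$ derivatives, the result is about $H^{2s}+\ell^2H^{s-1}$, where the scale $H$ is free. The minimum over $H$ is $\ell^{4s/(1+s)}$, and this leads to $\Phi(s)$.

### 6.2. Energy estimates in Nikolskii spaces

In Sections 6.2 and 6.3 we assume $u\in N^{s,1}_{\rm loc}(\Omega)$ with $0\le s<1$, and we fix an open $U\Subset\Omega$.

**Lemma 1.** For small $H$,
$$\int_U\!\int|\nabla f_H|\,dv\,dy\le CH^{s-1},\qquad\int_U\!\int m_H(y,v)\,\rho_H(y,dv)\,dy\le CH^s .$$

*Proof.* The first bound follows from (3) and $\nabla f_H=\int\nabla\phi_H(z)\Delta_{-z}f\,dz$. By (2) and integration by parts in $v$,
$$\operatorname{div}\int a\,f_H(1-f_H)\,dv=\int(1-2f_H)\,\partial_vm_H\,dv=-2\int m_H\,d\rho_H .$$
Moreover,
$$\int f_H(1-f_H)\,dv=\iint\phi_H(z)\phi_H(z')\,\big(u(y-z)-u(y-z')\big)_+\,dz\,dz',$$
which is $O(H^s)$ in $L^1_{\rm loc}$. Testing with a nonnegative cutoff equal to $1$ on $U$ gives the second bound. ∎

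**Lemma 2.** For small $H$ and all $L,\theta>0$,
$$\int_U\!\int m_H(y,v)\,\mathbf 1_{\{\rho_H(y,(v-L,v+L])\ge\theta\}}\,dv\,dy\le C\Big(\frac L\theta H^s+L^2H^{s-1}\Big).$$

*Proof.* We drop the index $H$. Let $G(0)=0$ and $G'(x)=\min(x/\theta,1)$ for $x\ge0$. For $v\le w$ put
$$W=f(y,v)-f(y,w)=\rho(y,(v,w]),\qquad\Gamma(v,w)=G'(W).$$
By (2),
$$a(v)\cdot\nabla G(W)=\Gamma\,\big[m'(v)-m'(w)\big]+\Gamma\,\big(a(w)-a(v)\big)\cdot\nabla f(w), \tag{5}$$
where $m'=\partial_vm$.

The function $\Gamma$ vanishes on the diagonal, decreases in $v$ and increases in $w$. Its variation in either variable is at most $\rho/\theta$. Since $m\geq 0$ is continuous, integration by parts gives
$$\int_{w-L}^w\Gamma\,m'(v)\,dv\le-\Gamma(w-L,w)\,m(w-L)+\frac1\theta\int_{(w-L,w]}m\,d\rho,$$
$$-\int_v^{v+L}\Gamma\,m'(w)\,dw\le-\Gamma(v,v+L)\,m(v+L)+\frac1\theta\int_{(v,v+L]}m\,d\rho .$$

Integrate (5) over the strip $0<w-v<L$, and let $V(y)$ be the integral of $a(v)G(W)$ over this strip. As $a$ is Lipschitz, we obtain
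$$\int m(v)\big[\Gamma(v,v+L)+\Gamma(v-L,v)\big]dv\le\frac{2L}\theta\int m\,d\rho+CL^2\int|\nabla f|\,dv-\operatorname{div}V .$$
The bracket is at least $1$ wherever $\rho(y,(v-L,v+L])\ge\theta$. Also $|V|\le CL^2$, because $G(W)\le W$ and the integral of $W$ over the strip is $L^2/2$. Test with a cutoff and apply Lemma 1. ∎

### 6.3. The iteration step

**Proposition 1.** For small $h$, all $|z|\le2h$ and all $\tau\in(0,1)$,
$$\big|\{(y,v)\in U\times\mathbb R:|\Delta_zf_h|>\tau\}\big|\le C\tau^{-7}h^{\Phi(s)}|\log h| .$$

*Proof.* After exchanging $y$ with $y+z$ and enlarging $U$, it suffices to treat $\Delta_zf_h>\tau$. Fix an open $U'$ with $U\Subset U'\Subset\Omega$, and put
$$\varepsilon=h^{\Phi(s)},\qquad H=\varepsilon^{2/(1+s)}.$$
For $\ell\in[\varepsilon,1]$, let $\lambda=c\ell^{1/\alpha}$ be as in Lemma 4, and let $T=2h/\lambda$. By the definition of $\Phi$ we have $h\le H$, and $T\to0$ uniformly in $\ell$ as $h\to0$. Moreover,
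$$\ell T\le Ch\ell^2\lambda^{-2}\le C\varepsilon H^{1-s}. \tag{6}$$

*Step 1. (Reduction to dyadic intervals.)* Let $I=[v^-,v^+]\subset[0,1]$ be a dyadic interval of length $\ell$, and put $L=16\ell/\tau$. Let $I^*$ and $I^{**}$ be its closed neighbourhoods of radii $L$ and $2L$. For fixed $\ell$, the intervals $I^{**}$ overlap at most $C/\tau$ times. Define
$$S_I=\{y\in U:\ f_h(y+z,v^+)-f_h(y,v^-)\ge\tau/4,\quad\rho_h(y,I^*)\ge\tau/2\}.$$

Fix $y$ and put $D(v)=\Delta_zf_h(y,v)$. This function is right-continuous and vanishes outside $[0,1)$. For $v<v'$ it satisfies $D(v')-D(v)\le\rho_h(y,(v,v'])$.

Consider the maximal intervals $J\subset\{D>\tau/2\}$ that meet $\{D>\tau\}$. Each satisfies $\rho_h(y,[\inf J,\sup J))\ge\tau/2$, so there are at most $2/\tau$ of them. If there are any, take the longest, and choose a dyadic $\ell\in(\tau|J|/16,\tau|J|/8]$.

The interior of $J$ contains at least $4/\tau$ dyadic intervals of length $\ell$. One of them, $I$, has $\rho_h(y,(v^-,v^+])\le\tau/4$. Since $J\subset I^*$, we get $y\in S_I$. Also $|\{v:D>\tau\}|\le32\tau^{-2}\ell$. Therefore
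$$|\{\Delta_zf_h>\tau\}|\le C\tau^{-2}\Big(\varepsilon+\sum_{\ell\ge\varepsilon}\ell\sum_{|I|=\ell}|S_I|\Big).$$
It remains to prove, for each dyadic $\ell\in[\varepsilon,1]$, that
$$\ell\sum_{|I|=\ell}|S_I|\le C\tau^{-5}\varepsilon. \tag{7}$$

*Step 2. (Dissipation near values that are taken.)* Choose a smooth $\eta_I$ with $\mathbf 1_{I^*}\le\eta_I\le\mathbf 1_{I^{**}}$, $|\eta_I'|\le C/L$ and $|\eta_I''|\le C/L^2$. Put $\theta=H/\ell$ and
$$P_I=\phi_H*\phi_h*\eta_I(u),\qquad O_I=\{y\in U':P_I>\theta\},\qquad e_I(v)=\int_{O_I+B_{3H}}m_{10H}(y,v)\,dy .$$
Since $\phi_{10H}\ge cH^{-n}$ on $B_{5H}$, we have
$$m(O_I+B_{2H},v)\le Ce_I(v). \tag{8}$$
For the same reason, $\rho_{10H}(y,I^{**})\ge c\theta$ for $y\in O_I+B_{3H}$. Apply Lemma 2 on a neighbourhood of $\overline{U'}$, with parameters $10H$, $5L$ and $c\theta$. Counting the overlap, we find
$$\sum_I\int_{I^{**}}e_I\,dv\le C\tau^{-3}\ell^2H^{s-1}. \tag{9}$$

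Lemma 4, applied to $I$ and $e_I$, provides levels $v_1<\dots<v_n$ and a decomposition $z=\sum t_ia(v_i)$ with $|t_i|\le T$. The *path of $y$* is the polygon with vertices $y_0=y$ and $y_i=y_{i-1}+t_ia(v_i)$. It ends at $y+z$. For small $h$, all paths starting in $U+B_H$ lie in $U'$.

Let $Z_I$ be the set of points of $U+B_H$ whose path is not contained in $O_I$. Split $S_I$ into
$$S_I'=\{y\in S_I:B_H(y)\subset Z_I\},\qquad S_I''=S_I\setminus S_I'.$$

*Step 3. (Paths that stay near $O_I$.)* Let $\mu=c_0\tau\lambda$. For small $c_0$, the intervals $J_i=[v_i-\mu,v_i+\mu]$ are disjoint and lie in $I$. Take smooth probability densities $\chi_i$ supported in $J_i$, with $|\chi_i'|\le C\mu^{-2}$, and put $g_i=\int\chi_if_h\,dv$. By (2),
$$|a(v_i)\cdot\nabla g_i|\le\frac{C\mu}h+\frac C{\mu^2}\int_{J_i}m_h\,dv .$$
Monotonicity in $v$ gives $f_h(\cdot,v^-)\ge g_1\ge\dots\ge g_n\ge f_h(\cdot,v^+)$. Thus, for $y\in S_I$,
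$$\frac\tau4\le\sum_i\big(g_i(y_i)-g_i(y_{i-1})\big)\le Cc_0\tau+\frac{CT}{\mu^2}\sum_i\int_0^1\!\!\int_{J_i}m_h\big(y_{i-1}+\sigma t_ia(v_i),v\big)\,dv\,d\sigma .$$
Fix $c_0$ so that $Cc_0\le1/8$.

For $y\in S_I''$ the path lies in $O_I+B_H$. We integrate over $S_I''$ and use (8) and Lemma 4(iii):
$$\tau|S_I''|\le\frac{CT}{\mu^2}\sum_i\int_{J_i}e_I\le\frac{CT}{\mu\ell}\int_Ie_I .$$
By (9) and (6),
$$\ell\sum_I|S_I''|\le C\tau^{-5}h\lambda^{-2}\ell^2H^{s-1}\le C\tau^{-5}\varepsilon .$$

*Step 4. (Paths that leave $O_I$.)* We have $\mathbf 1_{S_I'}\le\phi_H*\mathbf 1_{Z_I}$, and $\phi_h*\eta_I(u)\ge\tau/2$ on $S_I$. Moreover, $(P_I-\theta)_+$ vanishes somewhere on each path starting in $Z_I$. Hence
$$\frac\tau2|S_I'|\le\int_{Z_I}P_I\le\int_{U'}\min(P_I,\theta)+T\sum_i\int_{O_I}|a(v_i)\cdot\nabla P_I|. \tag{10}$$

Since $\eta_I(u)=\int\eta_I'f\,dv$, equation (2) gives
$$|a(v_i)\cdot\nabla P_I|\le C\int_{I^{**}}\big(|\phi_h*\nabla f_H|+L^{-2}\,\phi_h*m_H\big)\,dv .$$
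By Lemma 1, (8) and (9), the last term of (10), summed over $I$, is at most $C\tau^{-1}TH^{s-1}$.

For the other term put $R=\ell H^{(s-1)/2}\ge\ell$. For given $y$, at most $CR/(\tau\ell)$ of the intervals $I^{**}$ meet $[u(y)-R,u(y)+R]$. Each of these contributes at most $\theta$. The remaining $P_I(y)$ involve only points $y'\in B_{2H}(y)$ with $|u(y')-u(y)|>R$. Chebyshev's inequality therefore yields
$$\sum_I\int_{U'}\min(P_I,\theta)\le\frac C\tau\Big(\frac{\theta R}\ell+\frac{H^s}R\Big)\le\frac{C\varepsilon}{\tau\ell}.$$
With (6) we conclude that $\ell\sum_I|S_I'|\le C\tau^{-2}\varepsilon$. This proves (7). ∎

### 6.4. Proof of Theorem 1

Suppose $u\in N^{s,1}_{\rm loc}$ with $0\le s<s_*$, and put $s'=s+(\Phi(s)-s)/9$. Take $\tau=h^{s'-s}$. By (3) and Proposition 1, for $|z|\le2h$,
$$\|\Delta_zf_h\|^2_{L^2(U\times\mathbb R)}\le C\tau h^s+C\tau^{-7}h^{\Phi(s)}|\log h|\le Ch^{s'}. \tag{11}$$

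With $h_j=2^{-j}h$ we have
$$f=\phi_h*f_h+\sum_{j\ge0}(\phi_{h_{j+1}}-\phi_{h_j})*(f_{h_{j+1}}+f_{h_j}).$$
The $j$-th kernel has integral zero and is supported in $B_{h_j}$. By (11), the $j$-th term has $L^2$ norm at most $Ch_j^{s'/2}$ on a slightly smaller set. Taking $h=|z|$, we obtain $\|\Delta_zf\|_{L^2}^2\le C|z|^{s'}$ there. Since $U$ is arbitrary, (3) gives $u\in N^{s',1}_{\rm loc}$.

Boundedness of $u$ lets us start from $s_0=0$. By (4), the sequence $s_{i+1}=s_i+(\Phi(s_i)-s_i)/9$ increases to $s_*$. Every $s<s_*$ is therefore passed after finitely many steps.

Finally, let $B$ be a ball and $z$ a spatial shift. Local contraction gives $\|\Delta_zu(t)\|_{L^1(B)}\le\|\Delta_zu(t')\|_{L^1(B')}$ for $t'\in(t/2,t)$ and a larger ball $B'$. Averaging in $t'$ proves the assertion at time $t$. ∎

### 6.5. Proof of Theorem 2

Fix $T>0$. By finite speed of propagation we may assume that $u$ is periodic in $x$. By vanishing viscosity it suffices to prove an estimate, uniform in $\kappa>0$, for periodic classical solutions of
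$$u_t+F(u)_x=\kappa u_{xx},\qquad0\le u\le1 .$$
An *$\ell$-peak* is a closed interval containing a point at which $u(T,\cdot)$ exceeds both endpoint values by more than $\ell$.

**Lemma 3.** For $0<\ell<1$, there are at most $C\ell^{1-p}\log^2(2/\ell)$ disjoint $\ell$-peaks per period.

*Proof.* Let $t_0<t_1$. By the maximum principle, a point $(t_1,x)$ with $u>c$ can be joined to the line $t=t_0$ within $\{u>c\}$. The joining arc can be taken simple and polygonal, with interior in $t_0<t<t_1$. The same holds for $\{u<c\}$.

*Step 1. (Disjoint regions.)* Let $x_j$ be the distinguished point of the $j$-th peak, and put $V_j=u(T,x_j)-\ell$. Let $G_j$ be the component of $\{u>V_j\}$ in $[T/2,T]\times\mathbb R$ that contains $(T,x_j)$.

Both endpoints of the peak are joined to $t=T/2$ within $\{u<V_j\}$. So $G_j$ is bounded and meets $t=T$ only inside its own peak. Components of superlevel sets are nested or disjoint. Hence the $G_j$ and their periodic translates are disjoint, and their time slices satisfy
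$$\sum_j|G_j(t)|\le C. \tag{12}$$

The height $P_j(t)=\sup_{G_j(t)}u-V_j$ is nonincreasing and lies in $[\ell,1]$. Divide $[T/2,T]$ into $M=\lceil\log_2(2/\ell)\rceil$ equal parts. On one of them, say $[t_0,t_1]$, we have $P_j(t_0)\le2P$, where $P=P_j(t_1)$.

*Step 2. (Length of a slice.)* Take an arc $\gamma\subset G_j$ from $t=t_0$ to $t=t_1$ on which $u>V_j+P/2$. For $w\in(V_j,V_j+P/2)$ put
$$(g,q)=\mathbf 1_{G_j\cap\{u>w\}}\,\big(u-w,\ F(u)-F(w)-\kappa u_x\big).$$
Then $g\ge0$ and $g_t+q_x\le0$. Integrating on each side of $\gamma$ gives
$$\Big|\int_\gamma g\,dx-q\,dt\Big|\le\int g(t_0,x)\,dx\le2P\,|G_j(t_0)| .$$
The line integral equals $(t_1-t_0)F(w)$ plus an affine function of $w$. Lemma 5 therefore gives $cP^p/M\le P|G_j(t_0)|$, so $|G_j(t_0)|\ge c\ell^{p-1}/M$. Summing (12) over the $M$ possible values of $t_0$ proves the lemma. ∎

The lemma applies also to $1-u$, with the flux $-F(1-\cdot)$. At time $T$, let $b_h(x)$ be the distance from $u(x+h)$ to the interval with endpoints $u(x)$ and $u(x+2h)$. Then
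$$|\Delta_hu(x)|+|\Delta_hu(x+h)|=|\Delta_{2h}u(x)|+2b_h(x).$$

Let $0<s<1/(p-1)$, and note that $s<1$. Choose a maximal disjoint family of intervals $[x,x+2h]$ with $b_h(x)>\ell$. Lemma 3 shows that $|\{b_h>\ell\}|\le C\min(1,h\ell^{-1/s})$ in one period. Thus $\int b_h\le Ch^s$.

Consequently $\omega(h)=\|\Delta_hu(T)\|_{L^1}$ satisfies $\omega(h)\le\frac12\omega(2h)+Ch^s$. Iterating this inequality gives $\omega(h)\le Ch^s$. ∎

### 6.6. Proof of Theorem 3

Assumption 1 asks that the characteristic speeds be spread out. We arrange this by fast, small oscillations of $F$, which large shocks hardly feel. Choose
$$q>r,\qquad\gamma>1,\qquad\alpha<\beta<\frac1{\gamma q},$$
with $q$ close to $r$ and $\gamma$ close to $1/(r\alpha)$.

*Step 1. (The flux.)* For $k\ge1$ let $\delta=\delta_k=2^{-k}$, and cut $I_k=[\delta,2\delta]$ into thirds. Divide the middle third into $N=\lceil\delta^{1-\gamma}\rceil$ *cells* $J$ of equal length $\varepsilon=\varepsilon_k\simeq\delta^\gamma$. Define
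$$R(v)=\delta^{\gamma-1}\operatorname{dist}(v,\partial I')\ \text{ on each outer third }I',\qquad R(v)=\varepsilon^{\gamma-1}\operatorname{dist}(v,\partial J)\ \text{ on each cell }J,$$
and $R=0$ elsewhere. The function $R$ is $1$-Lipschitz.

We use two families of nonnegative functions.

- For a cell $J=[w,w']$, let $b_J(v)=\big((v-w)(w'-v)/\varepsilon\big)^{1+q}$ on $J$, and $b_J=0$ elsewhere.
- Fix $0\le\psi\in C_c^\infty(-1,2)$ with $\psi'=1$ on $[0,1]$. For each dyadic interval $Q$ with $|Q|\le\min_{3Q}R$, let $\psi_Q(v)=|Q|^{1+q}\psi\big((v-\min Q)/|Q|\big)$. Here $3Q$ is the concentric triple of $Q$.

With coefficients $\omega_J,\omega_Q\in[1,2]^d$, put
$$F=\sum_J\omega_Jb_J+\sum_Q\omega_Q\psi_Q .$$
The terms with $|Q|=2^{-j}$ together have $C^{1+r}$ norm $O(2^{-j(q-r)})$. The cells of $I_k$ contribute $O(\varepsilon_k^{q-r})$. Thus $F$ is bounded in $C^{1+r}$, uniformly in the coefficients.

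We now check the hypothesis of Lemma 6. A dyadic $Q\ni v$ with $|Q|\le\frac13\min(R(v),v-w)$ belongs to the family, and $\psi_Q$ vanishes on $[0,w]$. Hence
$$\Lambda(w,v)^{-\beta}\le CR(v)^{-q\beta}+C(v-w)^{-q\beta}.$$
The second term is integrable uniformly in $w$, since $q\beta<1$. The first has integral $O(\delta^{1-\gamma q\beta})$ over the outer thirds of $I_k$, and $O(\varepsilon^{1-\gamma q\beta})$ over a cell containing $w$.

On a cell to the right of $w$ we use $\Lambda\ge|b_J'|$ instead. Since $\int_J|b_J'|^{-\beta}\le C\varepsilon^{1-q\beta}$, such cells in $I_k$ contribute $O(\delta^{1-\gamma q\beta})$ in total. This is summable in $k$. By Lemma 6 we can fix the coefficients so that Assumption 1 holds with exponent $\alpha$.

The flux vanishes at all endpoints of cells and of thirds. Since $\sum_Q\psi_Q\le CR^{1+q}$, for a suitable constant $C_0$ we have
$$0\le F_1(v)\le H\operatorname{dist}(v,\partial I_k)\ \text{ on }I_k,\qquad H=C_0\delta^{\gamma(1+q)-1}, \tag{13}$$
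$$|F-\omega_Jb_J|\le\vartheta\,b_J\ \text{ on }J,\qquad\vartheta=C_0\varepsilon^{(\gamma-1)(1+q)}. \tag{14}$$

*Step 2. (A planar staircase.)* We use the classical chord condition. A stationary interface between states $w<w'$ with $F(w)=F(w')=0$ is an entropy shock if
$$\nu\cdot F(v)\ge0\quad\text{for }v\in[w,w'], \tag{15}$$
where the normal $\nu$ points towards $w'$. By (13), this holds for $\nu=e_1$.

Define $u_k$ for $0\le t\le1$ as follows. At each plane $x_1\in8H\mathbb Z$, place the Riemann solution with left state $2\delta$ and right state $\delta$. Its speeds are slopes of the concave envelope of $F_1$ on $I_k$, so by (13) they lie in $[-H,H]$.

In each period, let $u_k$ climb back from $\delta$ to $2\delta$ through stationary shocks. It crosses the lower third at $x_1=2H$ and the upper third at $x_1=6H$. Divide $(2H,6H)$ into $N$ strips of width $\ell=4H/N$, and cross the successive cells $J$ at the midplanes $x_1=c_J$ of these strips.

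The waves do not meet for $t\le1$, so $u_k$ is an entropy solution. It equals $\delta$ for $x_1\in(H,2H)$ and $2\delta$ for $x_1\in(6H,7H)$. Hence
$$|\Delta_{5He_1}u_k|=\delta\quad\text{on a fixed fraction of each period.} \tag{16}$$

*Step 3. (Corrugation, for $d\ge2$.)* Put $h=\vartheta\ell$ and $\xi_J=e_2-(\omega_{J,2}/\omega_{J,1})e_1$. Then $\xi_J\cdot\omega_J=0$ and $|\xi_J|\le4$. In every period, replace the plane $x_1=c_J$ by the surface
$$x_1-c_J-\frac\ell4\sin\frac{\xi_J\cdot x}h=0 .$$
It stays within its strip. Its normal $\nu=e_1-\frac\ell{4h}\cos(\xi_J\cdot x/h)\,\xi_J$ never vanishes, since $\nu\cdot\omega_J\ge1$. For $v\in J$, (14) gives
$$\nu\cdot F(v)\ge F_1(v)-\frac\ell{4h}|\xi_J|\,\vartheta\,b_J(v)\ge0,$$
because $F_1\ge b_J$. So (15) holds, and the modified $u_k$ is again an entropy solution.

Translation by $\pi he_2$ reverses the sine. Therefore
$$|\Delta_{\pi he_2}u_k|=\varepsilon\quad\text{where }|x_1-c_J|<\tfrac\ell4|\sin(\xi_J\cdot x/h)|. \tag{17}$$
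This set is a fixed fraction of each strip, and $h\simeq\varepsilon^{\gamma(1+q)+1-2/\gamma}$.

*Step 4. (One solution.)* Take $k_0$ large. Prescribe the initial datum $u_k(0)$ on the slab $1/(k+1)<x_1\le1/k$ for $k>k_0$. Use $u_{k_0}(0)$ to the right of these slabs, and $0$ for $x_1\le0$.

The zeros of $F$ accumulate at $0$, so $F'(0)=0$ and $|F'(v)|\le Cv$. The solution whose datum joins $u_{k+1}(0)$ to $u_k(0)$ across one interface has values in $[0,2\delta_k]$. For $t\le1$ it therefore agrees with $u_{k+1}$ and $u_k$ outside a layer of width $C\delta_k\ll k^{-2}$.

These solutions patch together in $\{x_1>0\}$. The result tends to $0$ uniformly as $x_1\downarrow0$, so its extension by zero is an entropy solution. By uniqueness it is the solution $u$ with the prescribed datum. Thus $u=u_k$ on the middle half of the $k$-th slab for $t\le1$.

For $d=1$, (16) gives shifts $z_k$ with
$$\|\Delta_{z_k}u(t)\|_{L^1(0,1)}\ge ck^{-2}\delta_k,\qquad|z_k|\simeq\delta_k^{\gamma(1+q)-1}.$$
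For $d\ge2$, (17) gives
$$\|\Delta_{z_k}u(t)\|_{L^1((0,1)^d)}\ge ck^{-2}\varepsilon_k,\qquad|z_k|\simeq\varepsilon_k^{\gamma(1+q)+1-2/\gamma}.$$
As $q\to r$ and $\gamma\to1/(r\alpha)$, the two exponents tend to $p-1$ and $p+1-2r\alpha$. We may therefore choose $q$ and $\gamma$ so that the relevant exponent exceeds $1/s$. Then $|z_k|^{-s}\|\Delta_{z_k}u(t)\|_{L^1}\to\infty$ for every $t\in[0,1]$. ∎

## 7. Appendix

### 7.1. Results on non-degenerate fluxes

**Lemma 4.** Let Assumption 1 hold. Let $I\subset[0,1]$ be an interval of length $\ell$, and let $0\le e\in L^1(I)$. With $\lambda=c\ell^{1/\alpha}$, there are $v_1<\dots<v_n$ in the middle half of $I$ such that

(i) every $z\in\mathbb R^n$ equals $\sum t_ia(v_i)$ with $|t_i|\le|z|/\lambda$;

(ii) $v_{i+1}-v_i\ge c\lambda$;

(iii) $\int_{v_i-\mu}^{v_i+\mu}e\le C\mu\ell^{-1}\int_Ie$ for $0<\mu\le\ell/4$.

**Lemma 5.** Under the hypotheses of Theorem 2, $\sup_I|F-l|\ge c|I|^p$ for every interval $I\subset[0,1]$ and every affine function $l$.

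The last lemma uses the moment method for locally nondeterministic processes, which goes back to Berman [1].

**Lemma 6.** Let $\psi_\iota\in C^2([0,1])$ be a countable family with $\sum(|\psi_\iota|+|\psi_\iota'|)$ uniformly convergent. Suppose that $F=\sum\omega_\iota\psi_\iota$ is bounded in $C^2$ uniformly in $\omega_\iota\in[1,2]^d$. For $w<v$ put
$$\Lambda(w,v)=\sup\{|\psi_\iota'(v)|:\psi_\iota=0\text{ on }[0,w]\}.$$
Assume that $\sup_w\int_w^1\Lambda(w,v)^{-\beta}dv<\infty$, where $0<\alpha<\beta\le1$. If the $\omega_\iota$ are independent and uniformly distributed, then almost surely $F$ satisfies Assumption 1 with exponent $\alpha$.

### 7.2. Proofs

*Proof of Lemma 4.* By the maximal theorem, (iii) holds at all points of a subset $G$ of the middle half with $|G|\ge\ell/4$. Assumption 1 gives $\sup_G|a\cdot\zeta|\ge(\ell/4K)^{1/\alpha}=:2\lambda$ for every unit $\zeta$. In particular, $a(G)$ spans $\mathbb R^n$.

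Choose $v_i\in G$ such that $|\det(a(v_1),\dots,a(v_n))|$ is at least half its supremum over $G^n$. By Cramer's rule, each $a(v)$ with $v\in G$ has coordinates of modulus at most $2$ in this basis. Hence $\sum_i|a(v_i)\cdot\zeta|\ge\lambda$ for every unit $\zeta$.

This sum is the support function of $\{\sum t_ia(v_i):|t_i|\le1\}$, so that set contains $\overline B_\lambda$. This is (i). Applying (i) to $z=a(v_{i+1})-a(v_i)$ gives $|z|\ge\lambda$, and (ii) follows because $a$ is Lipschitz. ∎

*Proof of Lemma 5.* Put $g=F-l$. By Assumption 1, $|g'(v)|\ge(|I|/K)^{1/\alpha}$ at some $v\in\overline I$. Take a subinterval of length $x\le|I|$ containing $v$. There $g$ differs from its Taylor polynomial at $v$ by $O(x^{1+r})$. Markov's inequality for that polynomial gives
$$|g'(v)|\le C\big(x^{-1}\sup_I|g|+x^r\big).$$
Choose $x=c_1|I|^{1/(r\alpha)}$ with $c_1$ small. This is admissible since $r\alpha\le1$. It yields $\sup_I|g|\ge cx|I|^{1/\alpha}\ge c|I|^p$. ∎

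*Proof of Lemma 6.* Fix a unit $\xi\in\mathbb R^d$ and $b\in\mathbb R$. Let $S=\{v:|\xi\cdot F'(v)-b|\le\lambda\}$. The variables $X_\iota=\xi\cdot\omega_\iota$ are independent, with densities bounded by $\sqrt d$.

For almost all $0=v_0<v_1<\dots<v_k$, we can choose indices $\iota_j$ with
$$\psi_{\iota_j}=0\ \text{ on }[0,v_{j-1}],\qquad|\psi_{\iota_j}'(v_j)|\ge\tfrac12\Lambda(v_{j-1},v_j)>0 .$$
These indices are distinct, and $X_{\iota_j}$ does not influence $\xi\cdot F'(v_i)$ for $1\le i<j$. Integrating successively in $X_{\iota_k},\dots,X_{\iota_1}$, we find
$$\mathbb P(v_1,\dots,v_k\in S)\le\prod_j\min\Big(1,\frac{C\lambda}{\Lambda(v_{j-1},v_j)}\Big)\le\prod_j\Big(\frac{C\lambda}{\Lambda(v_{j-1},v_j)}\Big)^\beta .$$
It follows that $\mathbb E|S|^k\le C_k\lambda^{k\beta}$, and so $\mathbb P(|S|>\lambda^\alpha)\le C_k\lambda^{k(\beta-\alpha)}$.

Since $F'$ is uniformly bounded, only bounded $b$ matter. For each dyadic $\lambda$, take a $c\lambda$-net of the relevant pairs $(\xi,b)$, with $O(\lambda^{-d})$ elements. Fix $k$ with $k(\beta-\alpha)>d$. By the Borel–Cantelli lemma, almost surely $|S|\le\lambda^\alpha$ on the whole net for all small dyadic $\lambda$. Hence $|S|\le C\lambda^\alpha$ for all $\xi$, $b$ and $\lambda$.

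Finally, write a unit vector as $\zeta=(\zeta_0,\zeta')$. If $|\zeta'|$ is small, then $|a\cdot\zeta|\ge1/2$. Otherwise divide by $|\zeta'|$ and apply the bound just proved. ∎
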